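\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{nots}[thm]{Notation}
\newtheorem{examp}[thm]{Example}

\newcommand{\be}{\mathbf{1}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\dimnuc}{\operatorname{dim}_{\mathrm{nuc}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}

\subjclass[2020]{46L05, 46L85}
\keywords{noncommutative covering dimension, decomposition rank, tensor products, $C(X)$-algebras}

\begin{document}

\title{The product theorem for decomposition rank}
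\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We prove that the decomposition rank of separable $C^*$-algebras satisfies the product inequality of classical dimension theory,
$\dr(A\otimes B)\le \dr A+\dr B$. We also show that the decomposition rank of a $C(X)$-algebra exceeds the supremum of the decomposition ranks of its fibres by at most $\dim X$. Both bounds are sharp, and they replace multiplicative ones. The proofs rest on a description of the invariant by covers instead of partitions of unity, and on a procedure which merges a coarse and a fine order zero approximation into a single one.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Two basic results on compact metrizable spaces are the product theorem, $\dim(X\times Y)\le \dim X+\dim Y$, and Hurewicz's theorem that a continuous map lowers dimension by at most the largest dimension of a fibre, cf.\ \cite{HW}. Covering dimension was extended to nuclear $C^*$-algebras by Kirchberg and Winter \cite{KW}, in the form of the decomposition rank, and then by Winter and Zacharias \cite{WZ}, in the form of the nuclear dimension. Both invariants count the order zero maps, or \emph{colours}, needed to approximate the identity map through finite-dimensional algebras.

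For tensor products, the estimate which has been available since \cite{KW} is
\[
\dr(A\otimes B)\le (\dr A+1)(\dr B+1)-1.
\]
It is obtained by giving each pair of colours a new colour. Carri\'on \cite{Car} proved the corresponding multiplicative estimate for $C(X)$-algebras. For spaces one saves colours by triangulating a product of two nerves. This has no evident counterpart for $C^*$-algebras, because the members of a noncommutative partition of unity need not commute with each other, and so do not define a map to a simplicial complex.

Better bounds are known where there is more structure. For subhomogeneous algebras the additive inequality follows from Winter's computation of their decomposition rank \cite{Win:subhom}. Tensoring with the Jiang--Su algebra $\mathcal Z$ can even lower the dimension: Tikuisis and Winter showed that $\dr(C(X)\otimes\mathcal Z)\le 2$ \cite{TW}, and a recent preprint \cite{OAI} gives $\dimnuc(A\otimes \mathcal Z)\le 1$ for all separable nuclear $A$. As far as we know, it has remained open whether the decomposition rank satisfies either of the two classical inequalities in general.

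We show that it satisfies both. For all separable $C^*$-algebras $A$ and $B$,
\[
\dr(A\otimes B)\le \dr A+\dr B
\]
(Theorem~\ref{product}), and for every separable $C(X)$-algebra $A$ over a compact metrizable space,
\[
\dr A\le \dim X+\sup_{x\in X}\dr A_x
\]
(Theorem~\ref{fibre}). No assumption is made on ideals, traces or $K$-theory, and no classification results are used.

Our approach has parallels with two ideas in \cite{WZ}. The first is the one which distinguishes nuclear dimension from decomposition rank: norm conditions are imposed on each colour separately, not on their sum. We isolate what a single colour of a decomposition rank approximation does, and call the resulting object a \emph{patch}. It turns out that $\dr A\le n$ as soon as there are arbitrarily fine systems of $n+1$ patches whose sums are uniformly bounded below (Theorem~\ref{covering}). So one may work with covers and recover the partition of unity at the end. The second idea appears in the treatment of extensions in \cite[Section~2]{WZ}, where one approximation is fixed first and a second one is fitted to it by means of an almost central element. There, the two approximations keep their own colours. Our main technical result, Theorem~\ref{merging}, says that a patch and a much finer patch can always share a colour, however they overlap. With these two tools, each of the main theorems follows from a short double induction.

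Some further ideas should be credited. The reuse of colours goes back to Brake and Winter's work on the Toeplitz algebra \cite{BW}; see \cite{ENSW} and \cite{EFS} for later developments. Theorem~\ref{merging} is an operator algebraic relative of the saturated unions of Bell and Dranishnikov \cite{BD}. The error in Theorem~\ref{covering} is removed by a geometric series, a device used in a different setting in \cite{Win:pure}. The inductions are modelled on the classical ones in \cite{HW}. We do not settle the corresponding problems for nuclear dimension, except insofar as $\dimnuc\le\dr$.

Section~\ref{order-zero} collects what we need about order zero maps. Patches are introduced in Section~\ref{patches} and merged in Section~\ref{merge}. Section~\ref{covers} contains the description of decomposition rank by covers. Tensor products and $C(X)$-algebras are treated in Sections~\ref{tensor} and~\ref{fields}. The last two sections contain examples and open problems.

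\section{Order zero maps}
\label{order-zero}

\noindent
A completely positive contractive (c.p.c.) map has \emph{order zero} if it sends orthogonal positive elements to orthogonal elements. We shall use two known results about such maps. The first is the structure theorem of \cite{WZ:oz}.

\begin{thm}
\label{structure}
Let $E$ be a unital $C^*$-algebra, let $\varphi:E\to A$ be a c.p.c.\ order zero map, and put $h:=\varphi(\be)$. There is a $*$-homomorphism $\pi:E\to A^{**}$ such that $\pi(\be)$ is the support projection of $h$ and
\[
\varphi(x)=h\pi(x)=\pi(x)h \quad\text{for } x\in E.
\]
If $f\in C_0((0,1])$ is a positive contraction, then $f(\varphi):=f(h)\pi(\,\cdot\,)$ is a c.p.c.\ order zero map with values in $C^*(\varphi(E))$.
\end{thm}

It follows that c.p.c.\ order zero maps with finite-dimensional domains are closed under tensor products, under multiplication by a positive contraction commuting with the range, and under direct sums when the images of the units are orthogonal.

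The second result expresses the projectivity of cones over finite-dimensional algebras; see \cite{Lor} and \cite[Proposition~1.2.4]{Win:cpr2}.

\begin{prop}
\label{lifting}
A c.p.c.\ order zero map from a finite-dimensional $C^*$-algebra to a quotient of a $C^*$-algebra $D$ lifts to a c.p.c.\ order zero map into $D$.
\end{prop}

The following observation will spare us from keeping track of the maps into the finite-dimensional algebras.

\begin{lem}
\label{downward}
Let $A$ be unital, let $F$ be finite-dimensional, and let $\varphi:F\to A$ be a c.p.c.\ order zero map. There is a unital completely positive map $\psi:A\to F$ such that
\[
\|\varphi\psi(a)-\varphi(\be)a\|\le 2\dist(\varphi(\be)a,\varphi(F))\quad\text{for } a\in A.
\]
\end{lem}

\begin{proof}
Write $F=\bigoplus_s F_s$ as a sum of matrix algebras, and put $t_s:=\|\varphi(\be_{F_s})\|$. By Theorem~\ref{structure},
\[
C^*(\varphi(F))\cong\bigoplus_s C_0\big(\operatorname{sp}(\varphi(\be_{F_s}))\setminus\{0\}\big)\otimes F_s,
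\]
with $\varphi(x)$ corresponding to $(\mathrm{id}\otimes x_s)_s$. In particular, $\|\varphi(x)\|=\max_s t_s\|x_s\|$.

If $t_s>0$, evaluation at $t_s$ gives a unital $*$-homomorphism $C^*(\be,\varphi(F))\to F_s$ which sends $\varphi(x)$ to $t_sx_s$. By Arveson's theorem it extends to a unital completely positive map $\psi_s:A\to F_s$, and $\varphi(F)$ lies in the multiplicative domain of $\psi_s$. If $t_s=0$, let $\psi_s$ be any unital completely positive map. Put $\psi:=\bigoplus_s\psi_s$.

For $a\in A$, $x\in F$ and $t_s>0$ we have
\[
\psi_s(\varphi(\be)a-\varphi(x))=t_s(\psi_s(a)-x_s).
\]
Hence $\|\varphi\psi(a)-\varphi(x)\|\le\|\varphi(\be)a-\varphi(x)\|$, and the triangle inequality finishes the proof.
\end{proof}

\section{Patches}
\label{patches}

\noindent
In this section we describe the decomposition rank in terms of the positive elements carried by the individual colours.

Recall from \cite{KW} that $\dr A\le n$ if the identity map of $A$ is a point-norm limit of compositions $\varphi\psi$ of c.p.c.\ maps
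\[
A\stackrel{\psi}{\longrightarrow}F^{(0)}\oplus\ldots\oplus F^{(n)}\stackrel{\varphi}{\longrightarrow}A,
\]
where the $F^{(i)}$ are finite-dimensional and $\varphi$ has order zero on each $F^{(i)}$. Algebras of finite decomposition rank are nuclear. For separable algebras, the decomposition rank does not increase on passing to an ideal and does not change on adjoining a unit \cite[Section~3]{KW}.

Until the end of Section~\ref{covers}, all algebras denoted by $A$ or $B$ are separable and unital. A \emph{test set} is a finite set of self-adjoint contractions.

\begin{defin}
\label{patch}
Let $\Ff\subset A$ be a test set and let $\eps>0$. A c.p.c.\ order zero map $\varphi:F\to A$, with $F$ finite-dimensional, is \emph{$(\Ff,\eps)$-fine} if
\[
\dist(\varphi(\be)a,\varphi(F))<\eps\quad\text{for } a\in\Ff.
\]
A positive contraction $u\in A$ is an \emph{$(\Ff,\eps)$-patch} if $\|u-\varphi(\be)\|<\eps$ for some $(\Ff,\eps)$-fine map $\varphi$.
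\end{defin}

In $C(X)$, a patch is essentially a function supported on a disjoint union of small open sets. We say that a statement holds for \emph{all sufficiently fine} patches if it holds for all $(\Ff,\eps)$-patches, for some $\Ff$ and $\eps$. We say that there are \emph{arbitrarily fine} patches with some property if there are such $(\Ff,\eps)$-patches for all $\Ff$ and $\eps$.

\begin{rems}
\label{basic}
\mbox{}
\begin{itemize}
\item[(i)] Zero is an $(\Ff,\eps)$-patch. If $u$ is an $(\Ff,\eps)$-patch, then so is $tu$ for $0\le t\le 1$.
\item[(ii)] Let $u$ and $\varphi$ be as in Definition~\ref{patch}, and let $a\in\Ff$. By Lemma~\ref{downward}, $\varphi(\be)a$ is within $2\eps$ of the self-adjoint element $\varphi\psi(a)$. So $\|[u,a]\|<6\eps$. Thus all sufficiently fine patches commute with a given finite subset of $A$ up to a given tolerance.
\item[(iii)] Given a test set $\Ff\subset A\otimes B$ and $\eps>0$, the element $x\otimes y$ is an $(\Ff,\eps)$-patch for all sufficiently fine patches $x\in A$ and $y\in B$. Indeed, if $\varphi$ is $(\{a\},\delta)$-fine and $\varphi'$ is $(\{b\},\delta)$-fine, then $\varphi\otimes\varphi'$ is $(\{a\otimes b\},4\delta)$-fine by Lemma~\ref{downward}. Such tensors $a\otimes b$ span a dense subspace, and the distance in Definition~\ref{patch}, as a function of the element being tested, is a seminorm dominated by the norm.
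\end{itemize}
\end{rems}

The forward implication below is the multiplicative domain argument of \cite[Lemma~3.5]{KW}.

\begin{prop}
\label{partition}
We have $\dr A\le n$ if and only if, for every test set $\Ff\subset A$ and every $\eps>0$, there are $(\Ff,\eps)$-patches $u_0,\ldots,u_n$ with
\[
(1-\eps)\be\le u_0+\ldots+u_n\le\be.
\]
\end{prop}

\begin{proof}
Suppose $\dr A\le n$, and let $\delta>0$. Choose an approximation $(\psi,\varphi)$ as in the definition, within $\delta$ on $\be$ and on $a$ and $a^2$ for all $a\in\Ff$. Put $u_i:=\varphi(\be_{F^{(i)}})$. Then
\[
(1-\delta)\be\le\varphi\psi(\be)\le\sum_i u_i\le\be.
\]
For $a\in\Ff$ and $x:=\psi(a)$, the Schwarz inequality gives
\[
0\le\varphi(x^2)-\varphi(x)^2\le\varphi\psi(a^2)-\varphi\psi(a)^2\le 3\delta\be.
\]
Write $\varphi=V^*\rho(\,\cdot\,)V$ in Stinespring form, with $\|V\|\le1$. For a contraction $y$ in the domain of $\varphi$,
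\[
\|\varphi(yx)-\varphi(y)\varphi(x)\|=\|V^*\rho(y)(\be-VV^*)\rho(x)V\|\le\|\varphi(x^2)-\varphi(x)^2\|^{\frac12}.
\]
Taking $y=\be_{F^{(i)}}$, we get $\dist(u_ia,\varphi(F^{(i)}))\le(3\delta)^{\frac12}+\delta$. So the $u_i$ are as required when $\delta$ is small.

Conversely, let $u_0,\ldots,u_n$ be as in the statement. Choose $(\Ff,\eps)$-fine maps $\varphi_i$ for the $u_i$, and maps $\psi_i$ as in Lemma~\ref{downward}. Then $\varphi:=\sum_i\varphi_i$ and $\psi:=\bigoplus_i\psi_i$ satisfy
\[
\|\varphi(\be)-\be\|\le(n+2)\eps\quad\text{and}\quad\|\varphi\psi(a)-a\|\le(3n+4)\eps\quad\text{for } a\in\Ff.
\]
Dividing $\varphi$ by $1+(n+2)\eps$ makes it contractive. Since $\Ff$ and $\eps$ were arbitrary, $\dr A\le n$.
\end{proof}

\section{Merging patches}
\label{merge}

\noindent
Consider two families of disjoint small open sets in a compact metric space, the second much finer than the first. Attach to each coarse set the fine sets which meet it, and keep the remaining fine sets as they are. The result is again a family of disjoint small sets.

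In a $C^*$-algebra, a single matrix block of the fine patch may lie partly inside and partly outside the coarse patch, so it has to be cut in two. Such a cut would normally destroy the approximation. We make it along a level set of the coarse patch. There the test set is close to the range of the coarse order zero map, and that range commutes with the cut.

\begin{nots}
For positive contractions $u,v,w\in A$ put
\[
\langle u,w,v\rangle:=u^{\frac12}wu^{\frac12}+(\be-u)^{\frac12}v(\be-u)^{\frac12}
\quad\text{and}\quad
u\vee v:=\langle u,\be,v\rangle.
\]
Both are positive contractions.
\end{nots}

\begin{thm}
\label{merging}
Let $0<\eps<1$ and let $u\in A$ be an $(\Ff,\eps)$-patch. There are a test set $\Gg\subset A$ and $\delta>0$ with the following property. If $v$ is a $(\Gg,\delta)$-patch, and $w$ is a positive contraction with $\|[w,b]\|<\delta$ for all $b\in\Gg$, then $\langle u,w,v\rangle$ is an $(\Ff,5\eps^{\frac12})$-patch.
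\end{thm}

\begin{proof}
Put $\eta:=\eps^{\frac12}$, and define $f,g\in C_0((0,1])$ by
\[
f(t):=\max\{t-\eta,0\},\qquad g(t):=\min\{t/\eta,1\}.
\]
Note that $fg=f$. Choose an $(\Ff,\eps)$-fine map $\varphi:F\to A$ such that $h:=\varphi(\be)$ satisfies $\|u-h\|<\eps$, and choose $\psi:A\to F$ by Lemma~\ref{downward}.

For $a\in\Ff$ put $\hat a:=g(\varphi)(\psi(a))$, a self-adjoint element of $C^*(\varphi(F))$. We have $g(h)=h'h$ and $g(\varphi)=h'\varphi$, where $h':=\max\{h,\eta\}^{-1}$ has norm at most $\eta^{-1}$. Since $\|ha-\varphi\psi(a)\|<2\eps$, it follows that
\begin{equation}
\label{local}
\|ag(h)-\hat a\|=\|g(h)a-\hat a\|\le 2\eta\quad\text{for } a\in\Ff.
\end{equation}

Suppose that the theorem fails. Let $(\Gg_k)$ be an increasing sequence of test sets whose union is dense in the set of self-adjoint contractions of $A$. For each $k$ there are $v_k$ and $w_k$ which satisfy the hypotheses for $(\Gg_k,1/k)$, such that
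\[
z_k:=\langle u,w_k,v_k\rangle
\]
is not an $(\Ff,5\eta)$-patch. Choose $(\Gg_k,1/k)$-fine maps $\Phi_k:E_k\to A$ with $\|v_k-\Phi_k(\be)\|<1/k$, and choose $\Psi_k:A\to E_k$ by Lemma~\ref{downward}.

Put $E:=\prod_kE_k$ and $A_\infty:=\prod_kA/\bigoplus_kA$, and regard $A$ as a subalgebra of $A_\infty$. Let $v,w,z\in A_\infty$ be the classes of $(v_k)$, $(w_k)$ and $(z_k)$. We obtain a c.p.c.\ order zero map $\Phi:E\to A_\infty$ and a c.p.c.\ map $\Psi:A\to E$ with
\[
\Phi(\be)=v\quad\text{and}\quad\Phi\Psi(a)=va\quad\text{for all } a\in A.
\]
Both $v$ and $w$ commute with $A$, so $z=uw+(\be-u)v$.

\medskip
\emph{Step 1: the cut.} Write $\Phi=v\Pi$ as in Theorem~\ref{structure}, with $\Pi:E\to A_\infty^{**}$. Then $p:=\Pi(\be)$ is the support projection of $v$. Hence $p$ commutes with $A$, and
\begin{equation}
\label{pi}
\Pi\Psi(a)=pa\quad\text{for } a\in A.
\end{equation}
So $x\mapsto p\varphi(x)$ is a c.p.c.\ order zero map from $F$ to the quotient $\Pi(E)$ of $E$. By Proposition~\ref{lifting} it lifts to a c.p.c.\ order zero map $\sigma=(\sigma_k):F\to E$.

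Let $q_k\in E_k$ be the spectral projection of $\sigma_k(\be)$ for the interval $[\eta,1]$. The projection $q:=(q_k)\in E$ commutes with $\sigma(F)$, because $\sigma(\be)$ does. Put
\[
Q:=\Pi(q)\quad\text{and}\quad Q':=\Pi(\be-q)=p-Q.
\]
These projections commute with $v$. They also commute with $\Pi\sigma(F)=p\varphi(F)$, and therefore with $\varphi(F)$. Since $\Pi\sigma(\be)=ph$, we have
\begin{equation}
\label{cut}
g(h)Q=Q,\qquad f(h)Q'=0,\qquad\|hQ'\|\le\eta.
\end{equation}
For $a\in\Ff$ we have $Q'\hat aQ=0$, so \eqref{local} and \eqref{cut} give
\begin{equation}
\label{leak}
\|Q'aQ\|=\|Q'(ag(h)-\hat a)Q\|\le2\eta.
\end{equation}

\medskip
\emph{Step 2: the enlarged coarse patch.} Since $vQ=\Phi(q)$ lies in $A_\infty$, so does
\[
c:=f(h)w+(\be-h)vQ.
\]
The two summands are positive, and they are dominated by $h$ and $\be-h$ respectively. So $c$ is a positive contraction. It commutes with $\varphi(F)$, and by \eqref{cut} it satisfies
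\[
cg(h)=c\quad\text{and}\quad cQ'=0.
\]
Thus $\alpha:=c\,g(\varphi)$ is a c.p.c.\ order zero map $F\to A_\infty$ with $\alpha(\be)=c$. By \eqref{local},
\begin{equation}
\label{coarse}
\|ca-\alpha\psi(a)\|=\|c(g(h)a-\hat a)\|\le2\eta\quad\text{for } a\in\Ff.
\end{equation}

\medskip
\emph{Step 3: what remains of the fine patch.} Let $\beta_k$ be the restriction of $f(\Phi_k)$ to $E_k':=(\be-q_k)E_k(\be-q_k)$. The induced map $\beta:\prod_kE_k'\to A_\infty$ is given by $\beta(y)=f(v)\Pi(y)$. Put $d:=\beta(\be-q)=f(v)Q'$. For $a\in\Ff$, \eqref{pi} and \eqref{leak} yield
\begin{equation}
\label{fine}
\big\|da-\beta\big((\be-q)\Psi(a)(\be-q)\big)\big\|=\|f(v)Q'aQ\|\le2\eta.
\end{equation}
Moreover,
\[
z-(c+d)=(u-h)(w-v)+(h-f(h))w-hvQ'+(v-f(v))Q'.
\]
The first term has norm at most $\eps$, and each of the other three has norm at most $\eta$. So
\begin{equation}
\label{weight}
\|z-(c+d)\|\le4\eta.
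\end{equation}

\medskip
\emph{Step 4: lifting.} Put $e_k:=\be-g(\Phi_k(\be-q_k))$. Since $\beta_k(\be-q_k)=f(\Phi_k(\be-q_k))$ and $(1-g)f=0$, the element $e_k$ is orthogonal to the range of $\beta_k$. The class of $(e_k)$ is $e:=\be-g(v)Q'$. As $cQ'=0$, we have $e\alpha(x)e=\alpha(x)$ for all $x\in F$. So $\alpha$ takes values in the image of $\prod_k\overline{e_kAe_k}$ in $A_\infty$. By Proposition~\ref{lifting}, it lifts to a sequence of c.p.c.\ order zero maps $\alpha_k:F\to\overline{e_kAe_k}$.

The maps $\alpha_k$ and $\beta_k$ have orthogonal ranges, so
\[
\varphi_k:=\alpha_k+\beta_k:F\oplus E_k'\to A
\]
is a c.p.c.\ order zero map. The class of $(\varphi_k(\be))$ is $c+d$. By \eqref{coarse} and \eqref{fine}, $\varphi_k$ is $(\Ff,5\eta)$-fine for large $k$. By \eqref{weight}, $\|z_k-\varphi_k(\be)\|<5\eta$ for large $k$. This contradicts the choice of $z_k$.
\end{proof}

\begin{cor}
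\label{union}
Let $0<\eps<1$ and $\kappa>0$, and let $u$ be an $(\Ff,\eps^2/25)$-patch. For all sufficiently fine patches $v$, the element $u\vee v$ is an $(\Ff,\eps)$-patch, and
\[
u\vee v\ge u,\qquad u\vee v\ge v-\kappa\be.
\]
\end{cor}

\begin{proof}
The first claim is Theorem~\ref{merging} with $w=\be$, and $u\vee v\ge u$ is clear. Finally, $u\vee v\ge\langle u,v,v\rangle$. By Remark~\ref{basic}(ii), the right hand side is within $\kappa$ of $v$ if $v$ is sufficiently fine.
\end{proof}

\section{Covers}
\label{covers}

\noindent
In topology, a cover is turned into a partition of unity by dividing by a sum of bump functions. This is not available to us, since the sum of the patches need not commute with the ranges of their order zero maps. Instead we let a fine cover take its share of the unit, use a coarser cover for what is left, and merge patches of the same colour.

\begin{thm}
\label{covering}
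We have $\dr A\le n$ if and only if there is $\gamma>0$ such that there are arbitrarily fine patches $u_0,\ldots,u_n\in A$ with
\[
u_0+\ldots+u_n\ge\gamma\be.
\]
\end{thm}

\begin{proof}
Necessity follows from Proposition~\ref{partition}. For sufficiency, call $\theta\in(0,1)$ \emph{admissible} if there are arbitrarily fine patches $u_0,\ldots,u_n$ with $\theta\be\le\sum_iu_i\le\be$. We may assume $\gamma<1$. Then $\gamma/(n+1)$ is admissible by Remark~\ref{basic}(i).

Let $\theta$ be admissible. We claim that so is every $\theta'$ with $0<\theta'<1-(1-\theta)^2$. Fix $\kappa>0$ such that
\[
\frac{1-(1-\theta)^2-\kappa}{1+\kappa}\ge\theta'.
\]
Given $\Ff$ and $0<\eps<1$, choose $(\Ff,\eps^2/25)$-patches $u_0,\ldots,u_n$ whose sum $u$ satisfies $\theta\be\le u\le\be$. Then choose patches $v_0,\ldots,v_n$ whose sum $v$ satisfies the same inequalities. Put
\[
w_i:=\be-\sum_{j\ne i}v_j\quad\text{and}\quad z_i:=\langle u_i,w_i,v_i\rangle.
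\]
The $w_i$ are positive contractions. If the $v_j$ are sufficiently fine, then each $z_i$ is an $(\Ff,\eps)$-patch, by Remark~\ref{basic}(ii) and Theorem~\ref{merging}.

By Remark~\ref{basic}(ii) again, we can make $z_i$ as close as we like to
\[
u_iw_i+(\be-u_i)v_i=v_i+u_i(\be-v).
\]
The sum of these elements over $i$ is $\be-(\be-u)(\be-v)$. So, for sufficiently fine $v_j$, the sum $\sum_iz_i$ is within $\kappa$ of
\[
\be-(\be-u)^{\frac12}(\be-v)(\be-u)^{\frac12},
\]
which lies between $(1-(1-\theta)^2)\be$ and $\be$. The $(\Ff,\eps)$-patches $(1+\kappa)^{-1}z_i$ therefore have a sum between $\theta'\be$ and $\be$. This proves the claim.

The supremum $s$ of the admissible numbers thus satisfies $0<s\le 1$ and $s\ge1-(1-s)^2$. Hence $s=1$, and Proposition~\ref{partition} gives $\dr A\le n$.
\end{proof}

\section{Tensor products}
\label{tensor}

\noindent
We can now prove the product theorem. The colours of the two factors are brought in one at a time, and each costs one colour in the tensor product. The choice of tensor norm is immaterial, since there is nothing to prove unless both factors are nuclear.

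\begin{thm}
\label{product}
For separable $C^*$-algebras $A$ and $B$,
\[
\dr(A\otimes B)\le\dr A+\dr B.
\]
\end{thm}

\begin{proof}
We may assume that $m:=\dr A$ and $n:=\dr B$ are finite. Since $A\otimes B$ is an ideal in the tensor product of the unitizations, we may also assume that $A$ and $B$ are unital. For $0\le p\le m+1$ and $0\le q\le n+1$, consider the following statement, in which empty lists and sums are allowed.

\medskip
\noindent
$P(p,q)$: \emph{There is $0<\gamma\le1$ such that there are arbitrarily fine patches
\[
z_1,\ldots,z_{p+q-1}\in A\otimes B,\qquad x_p,\ldots,x_m\in A,\qquad y_q,\ldots,y_n\in B
\]
with}
\[
\sum_{c=1}^{p+q-1}z_c+\sum_{i=p}^mx_i\otimes\be+\sum_{j=q}^n\be\otimes y_j\ge\gamma\be.
\]

\medskip
\noindent
Here the fineness may be prescribed in all three algebras at once. In $P(m+1,n+1)$ only the $m+n+1$ patches $z_c$ remain, so this statement gives the result by Theorem~\ref{covering}.

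We prove $P(p,q)$ by induction on $p+q$. If $p=0$, choose $x_0,\ldots,x_m$ by Proposition~\ref{partition} and let all other patches be zero. The case $q=0$ is symmetric.

Now let $p,q\ge1$, and let $\gamma$ and $\gamma'$ be constants for $P(p-1,q)$ and $P(p,q-1)$. Put $\kappa:=\gamma\gamma'/4$. Let test sets in $A\otimes B$, $A$ and $B$ be given, together with a tolerance $0<\eps<1$.

First use $P(p-1,q)$ to choose patches
\[
z_1,\ldots,z_{p+q-2},\qquad x_{p-1},\ldots,x_m,\qquad y_q,\ldots,y_n
\]
for the given test sets and the tolerance $\eps^2/25$. By Remark~\ref{basic}(iii), we can take $x_{p-1}$ so fine that $x_{p-1}\otimes y$ is a patch for the given data whenever $y\in B$ is a sufficiently fine patch. Put
\[
R:=\sum_{c=1}^{p+q-2}z_c+\sum_{i=p}^mx_i\otimes\be+\sum_{j=q}^n\be\otimes y_j
\quad\text{and}\quad X:=x_{p-1}\otimes\be,
\]
so that $R+X\ge\gamma\be$.

With these patches fixed, use $P(p,q-1)$ to choose patches
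\[
z'_1,\ldots,z'_{p+q-2},\qquad x'_p,\ldots,x'_m,\qquad y'_{q-1},\ldots,y'_n.
\]
Define $R'$ by the formula for $R$, using the primed patches, and put $Y:=\be\otimes y'_{q-1}$. Then $R'+Y\ge\gamma'\be$. Our candidates for $P(p,q)$ are
\begin{align*}
&z_c\vee z'_c\quad(1\le c\le p+q-2)\quad\text{and}\quad XY=x_{p-1}\otimes y'_{q-1} &&\text{in } A\otimes B,\\
&x_i\vee x'_i\quad(p\le i\le m)&&\text{in } A,\\
&y_j\vee y'_j\quad(q\le j\le n)&&\text{in } B.
\end{align*}
Let $S\in A\otimes B$ be their sum, formed as in $P(p,q)$.

Apply Corollary~\ref{union} in each of the three algebras. If the primed patches are sufficiently fine, then all the candidates are patches for the given test sets and $\eps$, and
\begin{equation}
\label{two}
S\ge R+XY,\qquad S\ge R'-\kappa\be.
\end{equation}
By Remark~\ref{basic}(ii), $Y$ commutes as well as we like with the fixed element $R$ once $y'_{q-1}$ is sufficiently fine. So we may also assume that
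\[
\|R^{\frac12}YR^{\frac12}-Y^{\frac12}RY^{\frac12}\|\le\kappa.
\]
Since $0\le Y\le\be$ and $X$ commutes with $Y$, we obtain
\[
R+XY\ge R^{\frac12}YR^{\frac12}+Y^{\frac12}XY^{\frac12}\ge Y^{\frac12}(R+X)Y^{\frac12}-\kappa\be\ge\gamma Y-\kappa\be.
\]
Adding the two inequalities in \eqref{two} now gives
\[
2S\ge\gamma Y+R'-2\kappa\be\ge\gamma(Y+R')-2\kappa\be\ge\tfrac12\gamma\gamma'\be.
\]
So $P(p,q)$ holds with the constant $\gamma\gamma'/4$, which does not depend on the test sets or on $\eps$.
\end{proof}

Since the nuclear dimension never exceeds the decomposition rank, induction yields the following.

\begin{cor}
\label{powers}
For separable $C^*$-algebras $A_1,\ldots,A_k$,
\[
\dimnuc(A_1\otimes\ldots\otimes A_k)\le\dr(A_1\otimes\ldots\otimes A_k)\le\dr A_1+\ldots+\dr A_k.
\]
\end{cor}

\section{$C(X)$-algebras}
\label{fields}

\noindent
A similar induction gives the analogue of Hurewicz's theorem. This time, the colours of the fibres which have not yet been brought in are only required to exist pointwise.

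Let $X$ be a compact metrizable space. A \emph{$C(X)$-algebra} is a $C^*$-algebra $A$ together with a unital $*$-homomorphism from $C(X)$ to the centre of its multiplier algebra. Its fibre at $x\in X$ is $A_x:=A/C_0(X\setminus\{x\})A$, and $a_x$ denotes the image of $a\in A$ in $A_x$. The function $x\mapsto\|a_x\|$ is upper semicontinuous, and its maximum is $\|a\|$.

\begin{nots}
Let $A$ be a separable unital $C(X)$-algebra, let $\Ff\subset A$ be a test set and let $\eps>0$. A positive contraction $y\in A$ is an \emph{$(\Ff,\eps)$-patch over} $O\subset X$ if there are a finite-dimensional $C^*$-algebra $F$, a c.p.c.\ order zero map $\varphi:F\to A$, and elements $b_a\in F$ for $a\in\Ff$, such that
\begin{equation}
\label{over}
\|(y-\varphi(\be))_x\|<\eps\quad\text{and}\quad\|(\varphi(\be)a-\varphi(b_a))_x\|<\eps
\end{equation}
for all $x\in O$ and $a\in\Ff$. In this case $y_x$ is an $(\Ff_x,\eps)$-patch in $A_x$ for every $x\in O$.

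For a self-adjoint element $s$, we write $s>\gamma$ if the spectrum of $s$ lies in $(\gamma,\infty)$.
\end{nots}

\begin{lem}
\label{spread}
In this situation, the following hold.
\begin{itemize}
\item[(i)] Every $(\Ff_x,\eps)$-patch in $A_x$ lifts to an $(\Ff,\eps)$-patch over an open neighbourhood of $x$.
\item[(ii)] For self-adjoint $s\in A$, the set $\{x\in X\mid s_x>\gamma\}$ is open.
\item[(iii)] For $l=1,\ldots,r$, let $y^{(l)}$ be an $(\Ff,\eps)$-patch over $O_l$, and let $\lambda_l\in C(X)$ be a positive contraction supported in $O_l$. If the $\lambda_l$ have pairwise disjoint supports, then $\sum_l\lambda_ly^{(l)}$ is an $(\Ff,\eps)$-patch in $A$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Lift the patch to a positive contraction, and lift its order zero map by Proposition~\ref{lifting}. For suitable $b_a$, the inequalities \eqref{over} hold at $x$. By upper semicontinuity they hold near $x$.

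(ii) For $M>\max\{\|s\|,\gamma\}$, the condition says that $\|(M\be-s)_x\|<M-\gamma$.

(iii) Let $\varphi^{(l)}$ and $b^{(l)}_a$ be as in \eqref{over}. The c.p.c.\ order zero map $\bigoplus_l\lambda_l\varphi^{(l)}$ and the elements $\bigoplus_lb_a^{(l)}$ satisfy \eqref{over} for $\sum_l\lambda_ly^{(l)}$ at every point of $X$. The norm in $A$ is attained in some fibre.
\end{proof}

\begin{thm}
\label{fibre}
Let $X$ be a compact metrizable space and let $A$ be a separable $C(X)$-algebra. Then
\[
\dr A\le\dim X+\sup_{x\in X}\dr A_x.
\]
\end{thm}

\begin{proof}
We may assume that $m:=\dim X$ and $n:=\sup_x\dr A_x$ are finite. The vector space $A\oplus C(X)$, with the product
\[
(a,\lambda)(b,\mu):=(ab+\lambda b+\mu a,\lambda\mu),
\]
is a unital $C(X)$-algebra. It contains $A$ as an ideal, and its fibres are obtained by adjoining a unit to the $A_x$. So we may assume that $A$ is unital. For $0\le p\le m+1$ and $0\le q\le n+1$, consider the following statement.

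\medskip
\noindent
$H(p,q)$: \emph{There is $\gamma>0$ with the following property. For every closed set $Y\subset X$ with $\dim Y<p$, every test set $\Ff\subset A$ and every $\eps>0$, there are $(\Ff,\eps)$-patches $z_1,\ldots,z_{p+q-1}\in A$ such that, for each $x\in Y$, there are $(\Ff_x,\eps)$-patches $y_q,\ldots,y_n\in A_x$ with}
\begin{equation}
\label{pointwise}
\sum_{c=1}^{p+q-1}(z_c)_x+\sum_{j=q}^ny_j>\gamma.
\end{equation}

\medskip
\noindent
For $Y=X$, the statement $H(m+1,n+1)$ provides $m+n+1$ arbitrarily fine patches whose sum is at least $\gamma\be$. So it gives the result by Theorem~\ref{covering}.

We use induction on $p+q$. If $p=0$, then $Y$ is empty and there is nothing to prove. If $q=0$, take all $z_c$ to be zero and apply Proposition~\ref{partition} in each fibre.

Now let $p,q\ge1$, and let $\gamma$ be a common constant for $H(p,q-1)$ and $H(p-1,q)$. Let $Y$, $\Ff$ and $0<\eps<1$ be given. By $H(p,q-1)$, applied with the tolerance $\eps^2/25$, there are $(\Ff,\eps^2/25)$-patches $z_1,\ldots,z_{p+q-2}$ with the corresponding property at each point of $Y$.

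By Lemma~\ref{spread}(i) and (ii), every point of $Y$ then has an open neighbourhood $O$ in $X$ over which there are $(\Ff,\eps)$-patches $y_{q-1},\ldots,y_n\in A$ with
\begin{equation}
\label{localcover}
\sum_{c=1}^{p+q-2}(z_c)_x+\sum_{j=q-1}^n(y_j)_x>\gamma\quad\text{for } x\in O.
\end{equation}
Since $\dim Y<p$, each point of $Y$ has arbitrarily small neighbourhoods in $Y$ whose boundaries in $Y$ have dimension less than $p-1$, cf.\ \cite{HW}. So $Y$ is covered by finitely many relatively open sets $W_1,\ldots,W_r$ with such boundaries, where each $W_l$ lies in a set $O_l$ as above. Denote the patches over $O_l$ by $y_j^{(l)}$. Put
\[
V_l:=W_l\setminus\bigcup_{l'<l}\overline{W_{l'}}\quad\text{and}\quad Z:=Y\setminus\bigcup_lV_l.
\]
The $V_l$ are pairwise disjoint and relatively open in $Y$. The closed set $Z$ lies in the union of the boundaries of the $W_l$, so $\dim Z<p-1$ by the sum theorem \cite{HW}.

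Apply $H(p-1,q)$ to $Z$, with a test set containing $\Ff$ and a tolerance below $\eps$, to obtain patches $z'_1,\ldots,z'_{p+q-2}$. By Corollary~\ref{union}, we can choose them so fine that the elements
\[
z''_c:=z_c\vee z'_c\qquad(1\le c\le p+q-2)
\]
are $(\Ff,\eps)$-patches satisfying
\begin{equation}
\label{both}
\sum_{c=1}^{p+q-2}z''_c\ge\sum_{c=1}^{p+q-2}z_c\quad\text{and}\quad\sum_{c=1}^{p+q-2}z''_c\ge\sum_{c=1}^{p+q-2}z'_c-\frac\gamma2\be.
\end{equation}
By Lemma~\ref{spread}(i) and (ii), there is an open set $U\supset Z$ such that, for each $x\in U$, there are $(\Ff_x,\eps)$-patches $y'_q,\ldots,y'_n\in A_x$ with
\begin{equation}
\label{nearZ}
\sum_{c=1}^{p+q-2}(z'_c)_x+\sum_{j=q}^ny'_j>\gamma.
\end{equation}

The sets $K_l:=V_l\setminus U$ form a partition of the compact set $Y\setminus U$ into relatively open sets, so they are compact. Choose positive contractions $\lambda_l\in C(X)$ with pairwise disjoint supports, such that $\lambda_l$ is supported in $O_l$ and equals $1$ on $K_l$. By Lemma~\ref{spread}(iii),
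\[
z''_{p+q-1}:=\sum_l\lambda_ly^{(l)}_{q-1}
\]
is an $(\Ff,\eps)$-patch in $A$.

We check that $z''_1,\ldots,z''_{p+q-1}$ satisfy \eqref{pointwise} with $\gamma/2$ in place of $\gamma$. At a point of $Y\cap U$, use the patches $y'_q,\ldots,y'_n$, together with \eqref{nearZ} and the second inequality in \eqref{both}. At a point $x\in K_l$ we have $(z''_{p+q-1})_x=(y^{(l)}_{q-1})_x$. There we use the patches $(y^{(l)}_q)_x,\ldots,(y^{(l)}_n)_x$, together with \eqref{localcover} and the first inequality in \eqref{both}. This proves $H(p,q)$.
\end{proof}

\section{Examples}
\label{examples}

\noindent
We record that the two main estimates are sharp, and compare them with the multiplicative ones in some standard situations.

\begin{examp}
For $A=C([0,1]^m)$ and $B=C([0,1]^n)$ we have $\dr(A\otimes B)=m+n$, since decomposition rank agrees with covering dimension for separable commutative algebras \cite{KW}. So equality is attained in Theorem~\ref{product} for all $m$ and $n$. Regarding $A\otimes B$ as a $C([0,1]^m)$-algebra gives the same for Theorem~\ref{fibre}. The inequalities can also be strict: the algebra $\mathcal Z\cong\mathcal Z\otimes\mathcal Z$ has decomposition rank one.
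\end{examp}

\begin{examp}
If $\dr A=n$, then Corollary~\ref{powers} bounds both the decomposition rank and the nuclear dimension of $A^{\otimes k}$ by $kn$. The multiplicative estimate gives $(n+1)^k-1$.
\end{examp}

\begin{examp}
The mapping torus of an automorphism of a separable $C^*$-algebra $A$ is a $C(\mathbb T)$-algebra with fibres isomorphic to $A$. Its decomposition rank is therefore at most $\dr A+1$. Similarly, let a finite group $G$ act freely on a compact metrizable space $X$ and arbitrarily on $A$. The crossed product by the diagonal action is a $C(X/G)$-algebra with fibres $M_{|G|}\otimes A$, so
\[
\dr\big((C(X)\otimes A)\rtimes G\big)\le\dim X+\dr A.
\]
\end{examp}

\begin{examp}
Let $A$ and $B$ be separable $C(X)$-algebras of finite decomposition rank. Their balanced tensor product over $C(X)$ has fibres $A_x\otimes B_x$. The two theorems together give
\[
\dr(A\otimes_{C(X)}B)\le\dim X+\sup_{x\in X}(\dr A_x+\dr B_x).
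\]
\end{examp}

\section{Outlook. Open problems.}
\label{outlook}

\noindent
The arguments above do not carry over to nuclear dimension. For a colour $\varphi^{(i)}$ of a nuclear dimension approximation, the element $\varphi^{(i)}(\be)a$ need not be close to the range of $\varphi^{(i)}$. So the estimate \eqref{local}, which makes the cut possible, is lost. This cannot be repaired by a better choice of approximations. The Toeplitz algebra has nuclear dimension one \cite{BW} but infinite decomposition rank, so it has no covers as in Theorem~\ref{covering} for any $n$.

\begin{question}
Is $\dimnuc(A\otimes B)\le\dimnuc A+\dimnuc B$ for all separable $C^*$-algebras? Does Theorem~\ref{fibre} hold for nuclear dimension?
\end{question}

These questions seem close to the problem, discussed in \cite{ENSW} and \cite{EFS}, of whether the nuclear dimension of an extension is the maximum of the nuclear dimensions of the ideal and the quotient. In each case one would like approximations of different fineness to share their colours.

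For compact metrizable spaces, strict inequality in the product theorem is governed by cohomological dimension. For $C^*$-algebras, $\mathcal Z$-stability is a second source of it.

\begin{prob}
Characterize the pairs of separable $C^*$-algebras of finite decomposition rank for which $\dr(A\otimes B)=\dr A+\dr B$.
\end{prob}

\end{document}
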